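\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{qn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{notn}{Notation}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\acl}{\alpha_{\mathrm{cl}}}
\newcommand{\icx}{\le_{\mathrm{icx}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sR}{\mathsf{R}}
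\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Poi}{Poi}

\title{A Giant Component in Random $k$-SAT\\ Beyond the Clustering Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\acl(k)$ be the clustering threshold of random $k$-SAT, defined through reconstruction. Wang, Yin, Yu and Zhang recently proved that almost all solutions are connected by single-variable flips at densities slightly below $\acl(k)$. We show that the giant component survives the threshold. For every large $k$ and every density
\[
\alpha\le \acl(k)+\frac{2^k}{k(\ln\ln k)^{16}},
\]
with high probability all but an exponentially small fraction of the solutions are connected by paths of $O_k(n)$ single flips. Thus clustering and disconnection are different transitions. The margin is best possible up to the power of $\ln\ln k$.

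The paths follow a local algorithm that is allowed to violate a few clauses, which are then repaired. The same algorithm finds a solution in polynomial time throughout this range.
\end{abstract}

\section{Introduction}

\subsection{Motivation and background}
Let $\Phi\sim\Phi_k(m,n)$ be a formula on $n$ variables with $m=\lfloor\alpha n\rfloor$ independent clauses, each uniform among the clauses on $k$ distinct variables. The \emph{solution graph} joins two solutions of $\Phi$ when they differ in one variable. The cavity method predicts a \emph{clustering threshold}, at which the distant variables of a random solution begin to carry information about a given variable~\cite{KMR07}. This threshold is often pictured as the point where the solution graph loses its giant component.

Chen, Mani and Moitra~\cite{CMM23} found a giant component for $\alpha\lesssim2^{k/6}$, allowing steps that change $O_k(\log n)$ variables. They conjectured that it persists up to $(1-o(1))2^k\ln k/k$. Wang, Yin, Yu and Zhang~\cite{WYYZ26} proved this conjecture with single flips, on the finer scale
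\[
\alpha_k(c)=\frac{2^k}{k}\,(\ln k+\ln\ln k+c).
\]
They locate the clustering threshold at $c=\gamma_*+o(1)$, where $\gamma_*\approx0.871$. They find a giant component up to a density just below it, and show that there is none once $c\ge\ln(34/13)\approx0.961$. This leaves a basic question.

\begin{qn}\label{q:main}
Does the giant component disappear at the clustering threshold?
\end{qn}

We show that the answer is no.

\subsection{Main results}
\begin{notn}
Throughout, $k$ is a sufficiently large constant, $\alpha>0$ is fixed, and $n\to\infty$. We write $L=\ln\ln k$, and ``whp'' means with probability $1-o(1)$. The number of solutions of $\Phi$ is $Z(\Phi)$, and $\mu_\Phi$ is the uniform distribution on them. Hamming distance is written $\|\sigma-\sigma'\|_1$. Two variables are adjacent if they share a clause.
\end{notn}

\begin{defn}[Clustering threshold]\label{d:rec}
Let $\sigma\sim\mu_\Phi$ and let $v$ be a uniformly random variable. Let $q_v$ be the probability that $\sigma(v)=1$ given $\Phi$. Let $q_{v,s}$ be this probability given also the values of all variables at distance at least $s$ from $v$. We say that \emph{non-reconstruction} holds at density $\alpha$ if
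\[
\lim_{s\to\infty}\limsup_{n\to\infty}\E|q_{v,s}-q_v|=0,
\]
and that \emph{reconstruction} holds otherwise. Let $\acl(k)$ be the supremum of the densities $\alpha\le2^{k-1}$ at which non-reconstruction holds.
\end{defn}

The threshold is defined in~\cite{WYYZ26} as the first onset of reconstruction. The supremum is at least as large, so using it only strengthens our results. The state of the art is the following.

\begin{thm}[{\cite[Theorems 1.1, 1.2 and 1.4]{WYYZ26}}]\label{t:known}
There is a constant $\gamma_*$ such that for every $\xi>0$ and all large $k$:
\begin{enumerate}[(a)]
\item for $\alpha\le\alpha_k(\gamma_*-L^{-1/16})$, non-reconstruction holds, and whp a $1-1/n$ fraction of the solutions are connected by paths of $O_k(n)$ single flips;
\item for $\alpha_k(\gamma_*+\xi)\le\alpha\le2^{k-1}$, reconstruction holds;
\item for $\alpha_k(\ln(34/13))\le\alpha\le2^{k-1}$, whp every component of the solution graph contains an exponentially small fraction of the solutions.
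\end{enumerate}
\end{thm}

In particular $\gamma_*\le\ln(34/13)$, and
\begin{equation}\label{e:window}
\alpha_k(\gamma_*-L^{-1/16})\le\acl(k)\le\alpha_k(0.97).
\end{equation}
Our proofs use Theorem~\ref{t:known} only through~\eqref{e:window}.

\begin{thm}[Connectivity]\label{t:main}
For all large $k$, let
\begin{equation}\label{e:range}
\alpha\le\acl(k)+\frac{2^k}{k(\ln\ln k)^{16}}.
\end{equation}
Whp over $\Phi\sim\Phi_k(m,n)$, all but a fraction $\exp(-2^{-k/50}n)$ of the pairs of solutions are joined by a path of length $O_k(n)$ in the solution graph. In particular, one component contains all but this fraction of the solutions.
\end{thm}

By~\eqref{e:window}, the range~\eqref{e:range} strictly contains that of Theorem~\ref{t:known}(a). It also reaches into the clustered phase, which answers Question~\ref{q:main}.

\begin{cor}[Clustered but connected]
For all large $k$, there is an interval of densities of length $2^k/(k(\ln\ln k)^{16})$ on which reconstruction holds and whp the solution graph has a giant component.
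\end{cor}

By Theorem~\ref{t:known}(c), such an interval has length $O(2^k/k)$. So the gap between clustering and disconnection is $2^k/k$, up to a power of $\ln\ln k$. We do not locate the disconnection point exactly. Our margin tends to zero on the scale of $c$, so it does not move the limiting constant $\gamma_*$.

The construction behind Theorem~\ref{t:main} also gives a search algorithm that works past the clustering threshold.

\begin{thm}[Search]\label{t:search}
For every large $k$, there is a randomized polynomial time algorithm that whp finds a solution of $\Phi\sim\Phi_k(m,n)$ at any density in the range~\eqref{e:range}.
\end{thm}

\subsection{Main techniques}
Above $\acl$, local updates that preserve $\mu_\Phi$ are expected to stay near their starting point. We therefore run our updates at positive temperature, giving each violated clause a small weight $\eps$. The main new estimate, Lemma~\ref{l:noise}, says that this noise raises the reconstruction threshold by $L^{-15}$ on the scale of $c$. The gain comes from a cancellation. A clause that forces a variable and a violated clause containing that variable exchange roles when the variable is flipped, so together they say nothing about its value.

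The dynamics can be started from any assignment $x$, once most of the clauses violated by $x$ are dropped. It is then stationary, and it moves far from $x$. At that distance, almost all of the dropped clauses are satisfied. We obtain a local map from arbitrary assignments to near-solutions. Applying it along a path in the cube from $\sigma$ to $\sigma'$ gives a chain of near-solutions with short steps (Algorithm~\ref{a:chain}).

The points of this chain violate about $L^{-12}n/(k\ln k)$ random clauses. We repair nearly all of them by flipping small trees of variables (Lemma~\ref{l:repair}). Each of these trees has size polynomial in $L$, apart from rare exceptions, and this cost determines our margin. A deterministic argument handles the remaining violations and turns the chain into a path of single flips (Theorem~\ref{t:local}). It tolerates a small adversarial set of clauses, which lets us pass from planted to uniform solutions by sprinkling.

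\subsection{Previous work}
\subsubsection{Connectivity}
The density in~\cite{CMM23} was raised to $2^{0.227k}$ in~\cite{CGG24}. Shattering above $(1+o(1))2^k\ln k/k$ is due to Achlioptas and Coja-Oghlan~\cite{ACO08}; see also~\cite{CP12}. The closest work is~\cite{WYYZ26}. Its proof also combines reversible local updates with repairs, uses forcing trees that avoid a given set, and shows that nearby solutions are connected. Forcing trees go back to Semerjian~\cite{Sem08}. The paths of~\cite{WYYZ26} are found by an efficient algorithm, whereas Theorem~\ref{t:main} only asserts that paths exist. Physicists have long noted that clusters might be separated by entropic barriers alone; see, for example,~\cite{ZK07}.

\subsubsection{Reconstruction}
Non-reconstruction for $\alpha\le2^k/\mathrm{poly}(k)$ was proved in~\cite{CLW25}. The constant $\gamma_*$ was identified for coloring problems by Budzynski and Semerjian~\cite{BS20}, following work of Sly~\cite{Sly09}. Our use of the square root of the likelihood ratio follows~\cite{BS20}. Showing that a small perturbation strictly moves a threshold is in the spirit of the enhancements of Aizenman and Grimmett~\cite{AG91}.

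\subsubsection{Search and transfer}
Coja-Oghlan's algorithm~\cite{CO10} finds solutions up to density $(1-o(1))2^k\ln k/k$. The transfer from planted to uniform solutions originates in~\cite{ACO08}. Our sprinkling inequality is of a type studied by Talagrand~\cite{Tal95}, and we prove it with Marton's coupling~\cite{Mar86}.

\subsection{Open questions}
The natural strengthening of Theorem~\ref{t:main} is a constant margin. We were unable to prove it.

\begin{conj}
There is a constant $c>\gamma_*$ such that, for all large $k$, the solution graph at density $\alpha_k(c)$ has a giant component whp.
\end{conj}

The cost of repairing a typical violated clause grows with $k$, so a proof probably has to bias the measure on solutions instead of violating clauses. It is also open whether the loss of the giant component has a sharp threshold.

\subsection{Organization}
Section~\ref{s:sparse} contains the deterministic argument. In Section~\ref{s:random} we prove Theorems~\ref{t:main} and~\ref{t:search}, assuming Lemma~\ref{l:noise}, which is proved in Section~\ref{s:trees}. Three routine lemmas are proved in Appendix~\ref{s:missing}.

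\section{Sparse CNFs}\label{s:sparse}

\subsection{Preliminaries}
We fix the constants
\[
\delta_1=2^{-k/100},\qquad\delta_2=2^{-k/200},\qquad\delta_3=2^{-k/300},\qquad r=\lceil\ln k\rceil,\qquad K=2000.
\]
For an assignment $z$ and a clause $c$, let $\tr_z(c)$, or simply $\tr(c)$, be the set of variables whose literal in $c$ is true. The other variables of $c$ are \emph{false in $c$}. The clause is \emph{violated} if $\tr(c)=\emptyset$, \emph{critical for $v$} if $\tr(c)=\{v\}$, and \emph{heavy} if $|\tr(c)|\ge2$. In expressions such as $c\cap B$, we identify $c$ with its set of variables.

\begin{defn}[Good assignment]
An assignment $z$ is \emph{$\delta$-good} for a $k$-CNF $\Phi$ if there are a set $B_0$ of at most $\delta n$ variables and a rank function $\rk$ from the variables to $\{1,\dots,r\}$ with the following properties. Call a clause \emph{ordinary} if it is not contained in $B_0$.
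\begin{enumerate}
\item[(G1)] No ordinary clause is violated. An ordinary clause that is critical for $v$ has a false variable of rank less than $\rk(v)$.
\item[(G2)] At most $k^2$ ordinary clauses are critical for any one variable.
\item[(G3)] Every set $B$ with $\delta_1n\le|B|\le\delta_3n$ satisfies
\[
\sum_{c\text{ ordinary},\ \tr(c)\subseteq B}(|c\cap B|-1)\le(1+k^{-1/2})|B|.
\]
\end{enumerate}
\end{defn}

Deleting clauses preserves goodness. Adding $\delta'n/k$ arbitrary clauses turns a $\delta$-good assignment into a $(\delta+\delta')$-good one, since their variables can be put into $B_0$.

\begin{defn}[Peelable formula]
A formula is \emph{peelable} if the following holds for every set $B$ with $|B|\le\delta_3n$. In every nonempty family of clauses that each have at least $K$ variables in $B$, some clause has a variable in $B$ that occurs in no other clause of the family.
\end{defn}

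\subsection{Connectivity near a good assignment}

\begin{thm}[Local connectivity]\label{t:local}
Let $\Phi$ be peelable, let $n$ be large, and let $z$ be $2\delta_1$-good for $\Phi$. Then $\Phi$ has a solution within distance $\delta_2n$ of $z$. Moreover, any two solutions within distance $2\delta_2n$ of $z$ are joined by a path of at most $2n$ flips.
\end{thm}

\subsubsection{Algorithm}
For each ordinary critical clause $c$, fix a false variable $h(c)$ as in (G1), and draw an arc from the true variable of $c$ to $h(c)$. For $B\supseteq B_0$, let $\overline B$ be the set of variables reachable from $B$ along arcs. Directed paths have fewer than $r$ arcs, so (G2) gives $|\overline B|\le(k^2+1)^r|B|$.

A clause $c$ is \emph{full} if $\tr(c)\subseteq B$ and $|c\cap B|\ge K$. Every clause contained in $B_0$ is full. A clause $c$ is an \emph{obstruction} if $\tr(c)\subseteq\overline B$, it is not full, and it is either heavy or critical with $h(c)\in B$. Algorithm~\ref{a:close} enlarges $B$ until no obstruction remains.

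\begin{algorithm}[ht]
\caption{Removing obstructions}\label{a:close}
\KwIn{a formula $\Phi$, a good assignment $z$, a set $B\supseteq B_0$}
$\cH\gets\emptyset$\;
\While{there is an obstruction $c$}{
For each $v\in\tr(c)\setminus B$, choose a shortest directed path from $B$ to $v$\;
Add the variables of these paths to $B$, and the clauses defining their arcs to $\cH$\;\label{ln:paths}
Add $c$ to $\cH$\;\label{ln:c}
For each clause just added to $\cH$, add its variables to $B$ until it is full\;\label{ln:pad}
}
\KwOut{$B$}
\end{algorithm}

We need two lemmas about this procedure.

\begin{lemma}\label{l:close}
If the input has size $b$ with $\delta_1n\le b\le5\delta_2n$, then Algorithm~\ref{a:close} stops with $|B|\le kb$.
\end{lemma}

\begin{lemma}\label{l:flip}
Suppose that $B\supseteq B_0$ has size at most $\delta_3n$ and has no obstruction. Then some solution agrees with $z$ outside $\overline B$, and any two such solutions are joined by a path of at most $2n$ flips.
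\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:local}]
Run Algorithm~\ref{a:close} on a superset of $B_0$ of size $\lceil2\delta_1n\rceil$. The output satisfies $|\overline B|\le(k^2+1)^rk\lceil2\delta_1n\rceil\le\delta_2n$, so Lemma~\ref{l:flip} gives a solution within distance $\delta_2n$. Given two solutions within distance $2\delta_2n$ of $z$, run the algorithm on a set of size $\lfloor5\delta_2n\rfloor$ containing $B_0$ and all variables where either differs from $z$. Then apply Lemma~\ref{l:flip} again.
\end{proof}

\subsubsection{Proof of Lemmas~\ref{l:close} and~\ref{l:flip}}

\begin{proof}[Proof of Lemma~\ref{l:close}]
Between iterations, every clause of $\cH$ is ordinary and full. We track
\[
X=\sum_{c\in\cH}(|c\cap B|-1)-|B|,
\]
which starts at $-b$. Each variable added in Line~\ref{ln:paths} or~\ref{ln:pad} raises the term of a clause of $\cH$ by one, so these lines do not decrease $X$.

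The obstruction $c$ was not in $\cH$, because it was not full. It does not define an arc of a chosen path, because those arcs end outside $B$. Hence Line~\ref{ln:c} increases $X$ by at least $t=\max\{|\tr(c)|-1,1\}$. The iteration adds at most $K(|\tr(c)|r+1)\le3Krt$ variables to $B$. Therefore
\[
X\ge\frac{|B|-b}{3Kr}-b.
\]
As long as $|B|\le\delta_3n$, (G3) gives $X\le k^{-1/2}|B|\le|B|/(6Kr)$, and so $|B|\le12Krb\le kb$. An iteration adds $O_k(1)$ variables and $kb\le\delta_3n/2$, so this bound holds throughout. The algorithm stops because every iteration enlarges $\cH$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:flip}]
Start from any assignment that agrees with $z$ outside $\overline B$. Clauses with $\tr(c)\not\subseteq\overline B$ are satisfied by all such assignments. We set variables in two stages, never violating a clause that is currently satisfied.

First set each $u\in\overline B\setminus B$ to $1-z(u)$, in order of increasing rank. This step could only violate a clause with $u\in\tr(c)\subseteq\overline B$. Such a clause is not full and is not an obstruction, so it is critical with $h(c)\in\overline B\setminus B$. The variable $h(c)$ has smaller rank, so it already satisfies $c$. After this stage, every clause that is not full is satisfied by a variable outside $B$.

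Next use peelability to list the full clauses as $c_1,c_2,\dots$, so that $c_i$ has a variable $u_i\in B$ that occurs in no later clause. For $i=1,2,\dots$, set $u_i$ to satisfy $c_i$. Earlier clauses stay satisfied by their own variables $u_j$, and later clauses do not contain $u_i$.

We end at a solution in which the variables not yet set can be flipped freely. The values that we set do not depend on the starting point. So two solutions are joined by a path that flips each variable at most twice.
\end{proof}

\section{Random $k$-CNFs}\label{s:random}

\subsection{Further preliminaries}
\begin{notn}
Choose a density $\alpha_0$ within $2^kL^{-16}/k$ of $\acl(k)$ at which non-reconstruction holds. Put
\[
\lambda_0=\frac{k\alpha_0}{2^k-1},\qquad\lambda=\lambda_0+L^{-15},\qquad\eps=\frac{1}{L^{12}\lambda^2},\qquad\nu=\lambda\Big/\binom{n-1}{k-1}.
\]
By~\eqref{e:window}, we have $\ln k\le\lambda_0<\lambda\le\ln k+L+0.98$.
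\end{notn}

A \emph{Poisson formula} contains an independent Poisson number of copies of each clause. Let $\Gamma$ be the Poisson formula in which all means equal $\nu$. Its density $2^k\lambda/k$ is at least $(1+1/k)\alpha$ for every $\alpha$ in the range~\eqref{e:range}.

\begin{defn}[Planted model with noise]
The \emph{planted model with noise $\eps'$} is a pair $(\Psi,z)$. Here $z$ is a uniform assignment, and $\Psi$ is a Poisson formula with mean $\nu$ on clauses satisfied by $z$ and mean $\eps'\nu$ on clauses violated by $z$.
\end{defn}

In this model each variable has $\Poi(\lambda)$ critical clauses. For noise $\eps$, the law of $z$ given $\Psi$ is the Gibbs measure $\mu_\Psi^\eps(z)\propto\eps^{\#\{\text{clauses violated by }z\}}$.

All random choices below are made using independent marks on variables and clauses. A rule is \emph{local} if its output at a variable depends only on the marked neighborhood of some radius $R(k)$. In our random formulas, the neighborhoods of two given variables converge to independent Galton--Watson trees. By Chebyshev's inequality, the number of variables or clauses at which a local event occurs is therefore whp within $o(n)$ of its expectation. We call this standard fact the \emph{local law of large numbers}.

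We use one further published result.

\begin{lemma}[{\cite[Lemma 22]{ACO08}; see also~\cite{CP12}}]\label{l:count}
For large $k$ and $\alpha\le2^{k-1}$, whp $\Phi\sim\Phi_k(m,n)$ satisfies $Z(\Phi)\ge2^n(1-2^{-k})^m\exp(-k2^{3-k}n)$. In particular,
\begin{equation}\label{e:count}
Z(\Phi)\ge2^n\exp\big(-(\alpha2^{-k}+0.6^k)n\big).
\end{equation}
\end{lemma}

The next two lemmas are proved in Appendix~\ref{s:missing}.

\begin{lemma}\label{l:peel}
For $\alpha\le2^k$, whp $\Phi\sim\Phi_k(m,n)$ is peelable.
\end{lemma}

\begin{lemma}[Sprinkling]\label{l:sprinkle}
Let $\P_p$ be the law of a random subset of a finite set that contains each element independently with probability $p$. Let $0<p<p'<1$. If $|\Phi\setminus\Phi'|\ge t$ for all $\Phi\in\cB$ and $\Phi'\in\cA$, then $\P_p(\cB)\,\P_{p'}(\cA)\le(p/p')^t$.
\end{lemma}

\subsection{Connectivity for random $k$-CNF solutions}
Let $\Gamma_{\sigma,\sigma'}$ consist of the clauses of $\Gamma$ that are satisfied by both $\sigma$ and $\sigma'$. We will deduce Theorem~\ref{t:main} from the following statement.

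\begin{prop}\label{p:chain}
Whp, uniformly over fixed assignments $\sigma$ and $\sigma'$, there is a sequence of $O_k(1)$ assignments from $\sigma$ to $\sigma'$ in which consecutive terms are within distance $\delta_2n$ and every term is $\delta_1$-good for $\Gamma_{\sigma,\sigma'}$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:main}]
For each pair $(\sigma,\sigma')$, let $\cA$ be the family of formulas that are satisfied by both assignments and admit a sequence as in Proposition~\ref{p:chain}. Call the pair \emph{bad} for $\Phi$ if both are solutions and $|\Phi\setminus\Phi'|>\delta_1n/k$ for all $\Phi'\in\cA$.

Suppose that $\Phi$ is peelable and that a pair of solutions is not bad. Then there is a sequence $z_0=\sigma,z_1,\dots,z_\ell=\sigma'$ with steps of length at most $\delta_2n$, all of whose terms are $2\delta_1$-good for $\Phi$. By Theorem~\ref{t:local}, there is a solution $w_i$ within distance $\delta_2n$ of $z_i$, and we may take $w_0=\sigma$ and $w_\ell=\sigma'$. Both $w_i$ and $w_{i+1}$ are within $2\delta_2n$ of $z_i$, so they are joined by at most $2n$ flips. By Lemma~\ref{l:peel}, it remains to count bad pairs.

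Let $\Phi^*$ have $\Poi(m)$ independent uniform clauses. Condition on $\sigma$ and $\sigma'$ being solutions. Then $\Phi^*$ contains each clause that both satisfy independently with some probability $p$. The formula $\Gamma_{\sigma,\sigma'}$ does so with probability $p'\ge(1+1/(2k))p$, and it lies in $\cA$ whp. By Lemma~\ref{l:sprinkle}, the pair is bad with conditional probability at most $2\exp(-\delta_1n/(3k^2))$.

Two assignments that agree on $qn$ variables are both solutions of $\Phi^*$ with probability at most $\exp(-m2^{-k}(2-q^k))$. At most $4^ne^{-0.02n}$ pairs have $q>0.6$, and $\alpha2^{-k}<0.02$. Hence
\[
\E[Z(\Phi^*)^2]\le O(1)\cdot4^n\exp\big(-(2\alpha2^{-k}-0.6^k)n\big).
\]
Conditioning $\Phi^*$ to have exactly $m$ clauses gives $\Phi_k(m,n)$ and costs a factor $O(\sqrt n)$. By Markov's inequality and~\eqref{e:count}, whp the fraction of pairs of solutions that are bad is at most
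\[
n\exp\big(3\cdot0.6^kn-\delta_1n/(3k^2)\big)\le\exp(-2^{-k/50}n).\qedhere
\]
\end{proof}

\subsubsection{Algorithm}
Give each clause of $\Gamma$ a uniform \emph{retention mark} in $[0,1]$, which is used for no other purpose. For an assignment $x$, let $\Psi_x^{\eps'}$ consist of the clauses satisfied by $x$, together with the violated clauses whose retention mark is at most $\eps'$. Write $\Psi_x=\Psi_x^\eps$. If $x$ is uniform, then $(\Psi_x^{\eps'},x)$ is the planted model with noise $\eps'$.

The \emph{dynamics} has parameters $\beta\in(0,1)$ and $Q$, and starts at $X_0(x)=x$. In round $t$, put each variable in a set $F_t$ independently with probability $\beta$. Split $F_t$ into connected components with respect to $\Psi_x$. To obtain $X_t(x)$, resample every component with at most $Q$ variables from $\mu_{\Psi_x}^\eps$, conditioned on all other variables. No clause meets two components, so a round is a local rule of radius $Q+1$. We use the same marks for all $x$.

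Each round preserves $\mu_{\Psi_x}^\eps$. So for uniform $x$, the pair $(\Psi_x,X_t(x))$ is again the planted model with noise $\eps$. By sign symmetry, the events considered below have the same probability for every fixed $x$.

We rely on three lemmas. The first says that noise defeats reconstruction at our density.

\begin{lemma}[Noise]\label{l:noise}
There is a constant $s$ with the following property. In the planted model with noise $\eps$, let $p$ be the probability that $z(v)=1$, given $\Psi$ and the values at distance at least $s$ from $v$. Then $\E(2p-1)^2\le1/2+o(1)$.
\end{lemma}

\begin{lemma}[Escape]\label{l:escape}
For every $\beta\in(0,1)$ there are constants $Q$ and $T$ such that, for each $x$, whp $\|X_T(x)-x\|_1\ge n/8$.
\end{lemma}

\begin{lemma}[Repair]\label{l:repair}
There is a local rule $\Rep$, with $\Rep(\Psi,z)=z$ whenever $z$ satisfies $\Psi$, such that the following holds. Let $(\Psi,z)$ be the planted model with noise $\eps'\le\eps$, and let $z'=\Rep(\Psi,z)$.
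\begin{enumerate}[(a)]
\item Whp $\|z'-z\|_1\le n/k$, and $z'$ is $\delta_1$-good for $\Psi$.
\item Let $E$ be a formula that is conditionally Poisson with means at most $\nu$, given $\Psi$, $z$, the marks, and possibly further information. Suppose that whp at most $\delta_1n/(2k)$ clauses of $E$ have fewer than two true literals under $z'$. Then whp $z'$ is $\delta_1$-good for $\Psi\cup E$.
\end{enumerate}
\end{lemma}

\begin{algorithm}[ht]
\caption{Finding a chain of good assignments}\label{a:chain}
\KwIn{the marked formula $\Gamma$, assignments $\sigma,\sigma'$, parameters $\beta,Q,T,J$}
List $\Rep(\Psi_\sigma^{j\eps/J},\sigma)$ for $j=0,\dots,J$\;\label{ln:one}
List $\Rep(\Psi_\sigma,X_t(\sigma))$ for $t=0,\dots,T$\;\label{ln:two}
Give the variables independent uniform labels in $\{1,\dots,J\}$, and let $x^j$ equal $\sigma'$ on labels at most $j$ and $\sigma$ elsewhere\;
List $\Rep(\Psi_{x^j},X_T(x^j))$ for $j=0,\dots,J$\;\label{ln:three}
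List the assignments of Lines~\ref{ln:one} and~\ref{ln:two} for $\sigma'$, in reverse order\;
\KwOut{the listed sequence, which runs from $\sigma$ to $\sigma'$}
\end{algorithm}

\begin{proof}[Proof of Proposition~\ref{p:chain}]
We run Algorithm~\ref{a:chain}. Let $R$ be the radius of $\Rep$. Choose $\beta$ so that the radius-$R$ ball around a variable in $\Gamma$ meets $F_t$ with probability at most $\delta_2/2$. Take $Q$ and $T$ from Lemma~\ref{l:escape}. Then choose $J$ so that, with probability at least $1-\delta_2/2$, the ball of radius $R+T(Q+1)$ contains no variable with a given label and no clause with retention mark in a given interval of length $\eps/J$.

By locality, consecutive terms can differ at a variable only if its ball contains one of these objects. By the local law of large numbers, whp all steps have length at most $\delta_2n$.

There are $O_k(1)$ terms, so it suffices to show that each is good whp. In Lines~\ref{ln:one} and~\ref{ln:two}, the formula given to $\Rep$ contains $\Gamma_{\sigma,\sigma'}$, and Lemma~\ref{l:repair}(a) applies. The same holds for $\sigma'$.

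In Line~\ref{ln:three}, write $x=x^j$ and $z'=\Rep(\Psi_x,X_T(x))$, and let $E=\Gamma\setminus\Psi_x$. Given $x$, this is a Poisson formula on the clauses violated by $x$, independent of $\Psi_x$ and of the marks used to compute $z'$. By Lemmas~\ref{l:escape} and~\ref{l:repair}(a), whp $\|z'-x\|_1\ge n/9$. The true variables of a clause of $E$ under $z'$ are those at which $z'$ differs from $x$. So the number of clauses of $E$ with fewer than two true literals is conditionally Poisson, with mean at most $2\lambda(8/9)^{k-1}n\le\delta_1n/(4k)$. By Lemma~\ref{l:repair}(b), whp $z'$ is $\delta_1$-good for all of $\Gamma$.
\end{proof}

\subsubsection{Proof of Lemma~\ref{l:escape}}
Take $x$ uniform and $s$ from Lemma~\ref{l:noise}. Choose $Q$ so that the radius-$s$ ball around a variable $v$ has more than $Q$ variables with probability at most $0.01$. Fix a formula $\Psi=\Psi_x$ in which this ball has at most $Q$ variables, and work in $L^2(\mu_\Psi^\eps)$.

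Let $W$ be the set of variables at distance less than $s$ from $v$, and let $\cP_W$ be the projection that resamples $W$. The transition operator $\cP$ of one round is an average of such projections, so $0\preceq\cP\preceq I$. The set $W$ is a component of $F_t$ with probability at least $a=(\beta(1-\beta))^Q$. Hence $I-\cP\succeq a(I-\cP_W)$.

Let $f(x)=2x(v)-1$ and $g=\cP^Tf$. Then
\[
a\|(I-\cP_W)g\|^2\le\langle g,(I-\cP)g\rangle\le\max_{0\le u\le1}u^{2T}(1-u)\le\frac1{2T},
\]
and therefore
\[
\langle f,\cP^Tf\rangle=\langle\cP_Wf,g\rangle+\langle f,(I-\cP_W)g\rangle\le\|\cP_Wf\|+(2aT)^{-1/2}.
\]
By Lemma~\ref{l:noise}, $\E\|\cP_Wf\|\le\sqrt{1/2}+o(1)$. For large $T$ we obtain $\E[f(x)f(X_T(x))]\le0.73$. So $x$ and $X_T(x)$ differ at $v$ with probability at least $0.135$. The local law of large numbers completes the proof.\qed

\subsubsection{Proof of Lemma~\ref{l:repair}}
Unless stated otherwise, the types of clauses refer to $z$. We call the violated clauses of $\Psi$ \emph{defects}.

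A \emph{repair tree} of depth at most $t$ rooted at $v$ is a set of variables of the following form. It consists of $v$ and, for each clause critical for $v$, a repair tree of depth at most $t-1$ rooted at a false variable of that clause. There are no trees of depth $0$, and we only use trees of depth less than $r$. Put
\[
(j_1,\ell_1)=(\lceil5L\rceil,L^5),\qquad(j_2,\ell_2)=(\lceil5\lambda\rceil,L^5),\qquad(j_3,\ell_3)=(\lfloor k/80\rfloor,\lambda^5).
\]
The following lemma is proved in Appendix~\ref{s:missing}.

\begin{lemma}\label{l:trees}
Consider the Galton--Watson tree in which every variable has $\Poi(\lambda)$ critical clauses, each with $k-1$ new false variables. Pin each variable independently with probability at most $10^{-3}$. For $i=1,2,3$, with probability at least $8j_i/k$ the root has a repair tree of size at most $\ell_i$ that contains no pinned variable.
\end{lemma}

\paragraph{The rule.}
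Start with $U_0=P_0=S=\emptyset$. For $i=1,2,3$, do the following.
\begin{enumerate}
\item Call a variable \emph{eligible} if it is the root of a repair tree of size at most $\ell_i$ that avoids $P_{i-1}$. Each unrepaired defect picks $j_i$ of its eligible variables, or all of them if there are fewer, and such a tree for each. Let $U_i$ be the union of $U_{i-1}$ and these trees.
\item Let $P_i$, the set of \emph{pinned} variables, contain every $v$ for which some heavy clause $c$ has $v\in\tr(c)\subseteq U_i\cup\{v\}$.
\item If one of the trees picked by a defect avoids $P_i$, add one such tree to $S$ and declare the defect repaired.
\end{enumerate}
Let $z'$ be $z$ with the variables of $S$ flipped. This rule is local.

Only unrepaired defects can be violated by $z'$. Indeed, a repaired defect contains a variable of $S$. A clause that is critical for a variable of $S$ has a false variable in $S$. Finally, suppose that a heavy clause had $\tr(c)\subseteq S$, and let $v\in\tr(c)$ be a variable that entered $S$ last, in round $i$. Then $\tr(c)\subseteq U_i$, so $v\in P_i$, a contradiction.

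\paragraph{Exposing the clauses.}
At stage $0$, expose the marks and all critical and violated clauses. At stage $i\in\{1,2,3\}$, expose the remaining heavy clauses that have at most one true variable outside $U_i$. The set $U_i$ is determined by the earlier stages. So the clauses exposed at stage $i$ form a Poisson formula, conditionally on those stages.

A heavy clause exposed earlier creates no new pins. This is because its true variable outside $U_{i-1}$, if it has one, is already pinned and so never enters $U_i$. A new clause that pins $v$ has another true variable in $U_i\setminus U_{i-1}$. As long as $|U_i|\le n/k$, the conditional mean number of such clauses is at most
\[
\kappa_i=3k\lambda\,|U_i\setminus U_{i-1}|/n.
\]
Two given variables lie in a common new clause with probability $O(1/n)$. Hence, on any bounded set determined by the earlier stages, the new pins are dominated by independent pins of probability $\kappa_i$, up to an error $o(1)$.

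Now explore the critical clauses to depth $r$, starting from the false variables of a uniformly chosen stage-$0$ clause, or from at most $k$ uniformly random variables. The resulting trees converge to independent copies of the tree in Lemma~\ref{l:trees}. By the previous paragraph, $P_i$ is dominated on them by independent pins of probability $\kappa_1+\dots+\kappa_i$.

\paragraph{Most defects are repaired.}
Let $d_i$ be the number of defects left after round $i$, and put $j_0=0$. We show by induction that whp
\begin{equation}\label{e:rounds}
d_i\le6\cdot2^{-j_i}\frac{n}{L^{12}k\lambda}\quad(0\le i\le3),\qquad\kappa_i\ell_i\le10^{-4}\quad(1\le i\le3).
\end{equation}
The bound on $d_0$ holds because the mean number of defects is at most $n/(L^{12}k\lambda)$. Since $|U_i\setminus U_{i-1}|\le d_{i-1}j_i\ell_i$, the bound on $d_{i-1}$ gives
\[
\kappa_i\ell_i\le18L^{-12}\,2^{-j_{i-1}}j_i\ell_i^2.
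\]
The right side tends to $0$ as $k\to\infty$, for each of $i=1,2,3$. In particular $|U_i|\le n/k$.

A uniformly chosen defect survives round $i$ only in one of two cases. It may have fewer than $j_i$ eligible variables, which has probability at most $e^{-3j_i}+o(1)$ by Lemma~\ref{l:trees} and the Chernoff bound. Or each of its $j_i$ trees, which are whp disjoint, may receive a new pin, which has probability at most $2^{-j_i}+o(1)$. The local law of large numbers now gives the bound on $d_i$. This proves~\eqref{e:rounds}, and also $\|z'-z\|_1\le n/k$.

\paragraph{Properties (G1) and (G2).}
Call a variable \emph{safe} if it is the root of a repair tree that avoids $P_3$. A clause of $\Psi$ with at most one true literal under $z'$ has at most one $z$-true variable outside $S$, so it has been exposed. Let $B_0$ consist of the variables of the following clauses:
\begin{enumerate}[(i)]
\item unrepaired defects;
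\item exposed clauses with fewer than two safe false variables;
\item exposed clauses containing a variable that lies in more than $k^2$ exposed clauses;
\item in part (b), clauses of $E$ with fewer than two true literals under $z'$.
\end{enumerate}

By~\eqref{e:rounds}, there are at most $2^{-k/80}n$ clauses of type (i). In the following estimates we work on the event~\eqref{e:rounds}. The expected number of exposed clauses is at most $n$, and the expected number with more than $k/2$ true literals is at most $2^{-k}n$. The rule never looks at the false variables of a heavy clause, so these are uniformly random given everything the rule uses. Thus Lemma~\ref{l:trees} with $i=3$ applies to the false variables of every kind of exposed clause. The expected number of clauses of type (ii) is therefore at most $(2^{-k}+k\cdot0.91^{k/2-1}+o(1))n$.

The number of exposed clauses containing a given variable is dominated by $\Poi(20k\lambda)$. So the expected number of clauses of type (iii) is at most $2^{-k}n$. By the local law of large numbers, whp types (i)--(iii) comprise at most $\delta_1n/(2k)$ clauses. Hence $|B_0|\le\delta_1n$.

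Property (G2) holds for $z'$ by (iii) and (iv), and no ordinary clause is violated. Give each safe variable outside $S$ the least depth of a repair tree that is rooted at it and avoids $P_3$. Give all other variables rank $r$. Let $c$ be an ordinary clause that is critical for $v$ under $z'$.

Suppose first that $v$ is safe and $v\notin S$. Then $v\notin P_3$, so $c$ is not heavy under $z$, and hence is critical for $v$ under $z$. It has a false variable with a shallower tree avoiding $P_3$. That variable is outside $S$, since otherwise it would be a second true literal under $z'$. In the remaining case $\rk(v)=r$. The clause has two safe false variables, and at most one of them lies in $S$. This proves (G1).

\paragraph{Property (G3).}
Fix $B$ with $|B|=\xi n$ and $\delta_1\le\xi\le\delta_3$. A clause with $\tr_{z'}(c)\subseteq B$ has $\tr_z(c)\subseteq B\cup U_3$. Consider six groups of clauses: those of the four stages, the unexposed clauses of $\Psi$ with $\tr_z(c)\subseteq B\cup U_3$, and the clauses of $E$ with this property.

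Each group is conditionally Poisson given the past. Each of its clauses has at most one true variable outside $B\cup U$, where $U$ is a set determined by the past and $|U|\le n/k$. (We discard a group if this size bound fails.) The mean number of its clauses with exactly $j$ variables in $B$ is therefore at most
\[
\nu\,\frac{(2|B|)^j}{j!}\,(k+1)\,\frac{(n+|U|)^{k-j}}{(k-j)!}\le kn\,\frac{(2k\xi)^j}{j!}.
\]
Let $Y$ be the sum of $(|c\cap B|-1)_+$ over all six groups, and put $e^\theta=1/(k^4\xi)$. Taking conditional expectations one group at a time gives
\[
\E e^{\theta Y}\le\exp\Big(6kn\sum_{j\ge2}\frac{(2k\xi)^j}{j!}e^{\theta(j-1)}\Big)\le e^{|B|}.
\]
There are at most $(e/\xi)^{|B|}$ sets of this size. So the probability that one of them has $Y>(1+k^{-1/2})|B|$ is at most $(e^2k^8\xi^{1/\sqrt k})^{|B|}\le2^{-|B|}$. Summing over $|B|\ge\delta_1n$ proves (G3) whp.\qed

\subsection{Finding a solution}
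\begin{proof}[Proof of Theorem~\ref{t:search}]
Add random clauses to $\Phi$ to obtain a copy of $\Gamma$; this is possible whp. Fix any assignment $x$, and compute $z'=\Rep(\Psi_x,X_T(x))$. The proof of Proposition~\ref{p:chain} shows that whp $z'$ is $\delta_1$-good for $\Gamma$, and hence for $\Phi$. The set $B_0$ and the ranks are defined explicitly in the proof of Lemma~\ref{l:repair}, and can be computed in polynomial time. Whp $\Phi$ is peelable. Algorithm~\ref{a:close} and the two stages in the proof of Lemma~\ref{l:flip} then produce a solution in polynomial time.
\end{proof}

\section{Reconstruction on trees}\label{s:trees}

\subsection{Preliminaries}
An \emph{experiment} $O$ is a pair of laws $\sP_0,\sP_1$ for an observation of a uniform bit, such that the posterior probability $p$ of the value $1$ has the same law as $1-p$. Every symmetric law on $[0,1]$ arises in this way, and we identify $O$ with the law of $p$. The \emph{perfect} experiment has $p\in\{0,1\}$. For $0\le t\le1/2$, put
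\[
\sR_t(O)=\E\min\{p,1-p,t\}=\int\min\{(1-t)\sP_1,t\sP_0\},\qquad\sB(O)=\E\,2\sqrt{p(1-p)}=\int\sqrt{\sP_0\sP_1}.
\]
If the observation of $O$ can be simulated from that of $O'$, then $\sR_t(O)\ge\sR_t(O')$. We will also use
\begin{equation}\label{e:risk}
\sR_t(O)\le\sqrt t\,\sB(O),\qquad2\,\E(p-t)_+=1-t-\sR_{\min\{t,1-t\}}(O)\quad(0\le t\le1),
\end{equation}
where $t\le1/2$ in the first formula.

We define an experiment $\cT_{a,\eps'}O$ about a root variable. For each of the two signs, the root occurs with that sign in $\Poi(2^{k-1}a)$ clauses. Each clause has $k-1$ further literals, with independent uniform truth values that are observed through $O$. Each violated clause is deleted with probability $1-\eps'$. We see the signs and the observations of the remaining clauses.

Let $\pi$ be the posterior probability that all $k-1$ further literals of a clause are false. Before deletion, $\pi$ is a product of $k-1$ independent copies of $p$, and expectations involving $\pi$ refer to this law. In particular $2^{k-1}\E\pi=1$. The clauses of each sign form a Poisson process. Deletion multiplies its intensity by $1-(1-\eps')\pi$ if the root does not satisfy that sign, and leaves it unchanged otherwise.

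Let $\tilde O_0$ be perfect, and let $\tilde O_{s+1}=\cT_{\lambda,\eps}\tilde O_s$. By local convergence, the law of the posterior $p$ in Lemma~\ref{l:noise} converges to $\tilde O_s$. We also write
\[
\cT=\cT_{\lambda_0,0},\qquad M(O)=2^{k-1}\lambda_0\,\E[\pi\sqrt{1-\pi}],\qquad\eta=\frac{\eps}{2k}=k^{-1-o(1)}.
\]

Finally, $X\icx Y$ means that $\E(X-t)_+\le\E(Y-t)_+$ for all real $t$. Equivalently, $\E F(X)\le\E F(Y)$ for all increasing convex $F$. This order is preserved by products of independent nonnegative variables. By Strassen's theorem~\cite{Str65}, bounded variables with $X\icx Y$ can be coupled so that $\E[Y\mid X]\ge X$.

\subsection{Noise raises the threshold}
We need three lemmas. The first turns non-reconstruction in the random formula into an approximate orbit of $\cT$.

\begin{lemma}\label{l:orbit}
There are experiments $O_0,\dots,O_{s^*}$ such that $O_0$ is perfect, $\sR_{1/2}(O_{s^*})\ge1/10$, and
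\[
\sR_t(O_{s+1})\le\sR_t(\cT O_s)+k^{-3}\qquad\text{for all $t$ and all $s<s^*$.}
\]
\end{lemma}

The second shows that half of the noise pays for the increase from $\lambda_0$ to $\lambda$, up to a small error.

\begin{lemma}\label{l:gain}
Let $O$ be an experiment.
\begin{enumerate}[(a)]
\item If $M(O)\le100L^2$, then $\sB(\cT O)\le k^{-0.9}$, and $\sR_t(\cT_{\lambda,\eps/2}O)\ge\sR_t(\cT O)-\eta/8$ for all $t$.
\item If $M(O)>100L^2$, then $\sR_{1/2}(\cT_{\lambda,\eps/2}O)\ge\lambda^2/k$.
\end{enumerate}
\end{lemma}

The third shows that the other half absorbs this error, so that errors do not accumulate.

\begin{lemma}\label{l:absorb}
Let $\tilde O$ and $O$ have posteriors $\tilde p$ and $p$.
\begin{enumerate}[(a)]
\item If $\sR_t(\tilde O)\ge\sR_t(O)-\eta/4$ for all $t$, and $\sR_\eta(O)\le\eta/2$, then $(1-\eta)\tilde p\icx p$.
\item If $(1-\eta)\tilde p\icx p$, then $\sR_t(\cT_{\lambda,\eps}\tilde O)\ge\sR_t(\cT_{\lambda,\eps/2}O)$ for all $t$.
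\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:noise}]
Take the experiments of Lemma~\ref{l:orbit}. We have $M(O_{s^*-1})>100L^2$, since otherwise Lemma~\ref{l:gain}(a) would give $\sR_{1/2}(O_{s^*})\le k^{-0.9}+k^{-3}$. Let $s$ be the least index with $M(O_s)>100L^2$.

We claim that the posteriors of $\tilde O_i$ and $O_i$ satisfy $(1-\eta)\tilde p_i\icx p_i$ for all $i\le s$. This is clear for $i=0$. Suppose it holds for some $i<s$. By Lemmas~\ref{l:absorb}(b), \ref{l:gain}(a) and~\ref{l:orbit},
\[
\sR_t(\tilde O_{i+1})\ge\sR_t(\cT_{\lambda,\eps/2}O_i)\ge\sR_t(\cT O_i)-\eta/8\ge\sR_t(O_{i+1})-\eta/4.
\]
Also, $\sR_\eta(O_{i+1})\le\sqrt\eta\,k^{-0.9}+k^{-3}\le\eta/2$ by~\eqref{e:risk}. So Lemma~\ref{l:absorb}(a) proves the claim for $i+1$.

Lemmas~\ref{l:absorb}(b) and~\ref{l:gain}(b) now give $\sR_{1/2}(\tilde O_{s+1})\ge\lambda^2/k$. Hence $2\E\tilde p_{s+1}^2\le1-\lambda^2/k$. We apply formula~\eqref{e:hell} below, with $\lambda$ in place of $\lambda_0$ and $(1-\eps)\pi$ in place of $\pi$. Since $1-\sqrt{1-u}\le u$, it gives
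\[
\sB(\tilde O_{s+2})\ge\exp\big(-\lambda(1-\lambda^2/k)^{k-1}\big)\ge3/4.
\]
Finally, $\E(2\tilde p_{s+2}-1)^2\le2(1-\sB(\tilde O_{s+2}))\le1/2$.
\end{proof}

\subsubsection{Proof of Lemmas~\ref{l:gain} and~\ref{l:absorb}}

\begin{proof}[Proof of Lemma~\ref{l:gain}]
Let $\sP_0,\sP_1$ be the laws of $\cT O$, and write $M=M(O)$ and $\sB=\sB(\cT O)$. From the densities of Poisson processes, $\sqrt{\sP_0\sP_1}=\sB\cdot\sP^*$, where
\begin{equation}\label{e:hell}
\sB=\exp\big(-2^{k-1}\lambda_0\,\E(1-\sqrt{1-\pi})^2\big),
\end{equation}
and $\sP^*$ is the law under which the intensity of each sign is multiplied by $\sqrt{1-\pi}$. We have
\[
\pi-2\pi\sqrt{1-\pi}\le(1-\sqrt{1-\pi})^2\le\pi-\pi\sqrt{1-\pi}.
\]
Therefore $e^{-\lambda_0+M}\le\sB\le e^{-\lambda_0+2M}$, which gives the first claim in (a).

Let $N$ be the true number of clauses that are critical for the root, and let $\bar N=\lceil1000L^2\rceil$. Write $\sP_b=\sP_b^\le+\sP_b^>$ according to whether $N\le\bar N$. Put $\sR_t^\le=\int\min\{(1-t)\sP_1^\le,t\sP_0^\le\}$.

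\emph{The cancellation.} The clauses of $\cT_{\lambda,\eps/2}O$ fall into three independent families:
\begin{itemize}
\item the clauses of $\cT O$, which we call \emph{base} clauses;
\item extra satisfied clauses, of which $\Poi(g)$ are critical for the root, where $g=L^{-15}$;
\item $\Poi(a)$ violated clauses, where $a=\lambda\eps/2$.
\end{itemize}
The extra clauses that are not critical for the root are independent of its value, so we may ignore them. We describe a more informative experiment, with three kinds of outcome.
\begin{enumerate}
\item If there are no extra critical clauses and no violated clauses, show the base clauses.
\item Suppose there are no extra critical clauses, there is exactly one violated clause, and $N\le\bar N+1$. Select at most one critical base clause, each with probability $1/(\bar N+1)$. If one is selected, show the other base clauses. Separately, show the selected and the violated clause, without saying which is which.
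\item In all other cases, show everything, including the root.
\end{enumerate}
Given that the root is $b$, the first outcome has law $e^{-g-a}\sP_b$. In the second outcome, the two special clauses have opposite signs, and all their other literals are false. So what we see of them has the same law for both values of $b$. By the Mecke formula for Poisson processes, the other base clauses in this outcome have law
\[
e^{-g-a}\,\frac{a\lambda_0}{\bar N+1}\,\sP_b^\le.
\]
Hence
\begin{equation}\label{e:tie}
\sR_t(\cT_{\lambda,\eps/2}O)\ge e^{-g-a}\Big(\sR_t(\cT O)+\frac{a\lambda_0}{\bar N+1}\,\sR_t^\le\Big).
\end{equation}
The coefficient $a\lambda_0/(\bar N+1)$ has order $L^{-14}$, while $g+a=O(L^{-15})$. Since $\sR_t(\cT O)\ge\sR_t^\le$, the right side of~\eqref{e:tie} is at least $\sR_t^\le$.

\emph{Part (a).} For nonnegative numbers,
\[
\min\{x+x',y+y'\}\le\min\{x,y\}+\min\{x',y+y'\}+\min\{x+x',y'\}.
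\]
By symmetry and the Cauchy--Schwarz inequality, it follows that
\[
\sR_t(\cT O)-\sR_t^\le\le2\int\sqrt{\sP_1^>\sP_0}\le2\sB\Big(\int\frac{d\sP_1^>}{d\sP_1}\,d\sP^*\Big)^{1/2}.
\]
Given the observation and the root value $1$, each clause of the satisfied sign is critical independently with probability $\pi$. So the last integral equals $\P(\Poi(M)>\bar N)$, which is at most $e^{-1400L^2}$. The difference is therefore at most $2e^{-\lambda_0-500L^2}\le\eta/8$.

\emph{Part (b).} Under $\sP^*$, the log-likelihood ratio $\ell$ is a sum of terms $\pm\ln(1-\pi)$. It has mean zero and variance
\[
V=2^k\lambda_0\,\E[\sqrt{1-\pi}\,\ln^2(1-\pi)].
\]
Considering separately the cases $\pi\le1/2$, $\lambda_0^{-4}\le1-\pi<1/2$ and $1-\pi<\lambda_0^{-4}$, we find
\[
\sqrt{1-\pi}\,\ln^2(1-\pi)\le34L^2\pi\sqrt{1-\pi}+\pi/\lambda_0.
\]
Thus $V\le68L^2M+2\le M^2$. By Jensen's inequality,
\[
2\sR_{1/2}(\cT O)=\sB\int e^{-|\ell|/2}\,d\sP^*\ge\sB e^{-\sqrt V/2}\ge e^{-\lambda_0+50L^2}.
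\]
Together with~\eqref{e:tie} and $e^{-\lambda_0}\ge1/(3k\ln k)$, this proves (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:absorb}]
(a) We must show that $\E((1-\eta)\tilde p-t)_+\le\E(p-t)_+$. This is clear for $t\le0$ and for $t\ge1-\eta$. For the other values of $t$, apply~\eqref{e:risk} at $t/(1-\eta)$ to get
\[
\E((1-\eta)\tilde p-t)_+\le\E((1-\eta)p-t)_++\eta/8.
\]
Pointwise, $(p-t)_+-((1-\eta)p-t)_+\ge(p-1+\eta)_+$. The right side has expectation $(\eta-\sR_\eta(O))/2\ge\eta/4$, which suffices.

(b) Let $\tilde\pi$ and $\pi$ be the products for $\tilde O$ and $O$. Since $(1-\eta)^{k-1}\ge1-\eps/2$, we have
\[
X:=(1-\eps)\tilde\pi\icx(1-\eps/2)\pi=:Y.
\]
Couple these variables so that $\bar X:=\E[Y\mid X]\ge X$. Given the observation of $\cT_{\lambda,\eps/2}O$, replace the value $Y$ of each clause by a sample of $X$ given $Y$. Keep the clause with probability $X/\bar X$, read as $1$ if $\bar X=0$. Then add independent clauses of both signs, with intensity $1-X/\bar X$ relative to $2^{k-1}\lambda$ times the law of $X$.

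The resulting relative intensity is $1$ for the satisfied sign. For the other sign it is $(1-\bar X)X/\bar X+1-X/\bar X=1-X$. We have thus simulated the signs and the values $X$ in $\cT_{\lambda,\eps}\tilde O$, and these determine its posterior.
\end{proof}

\subsubsection{Proof of Lemma~\ref{l:orbit}}
Let $\Phi$ be the random formula of density $\alpha_0$, and let $\sigma\sim\mu_\Phi$. We discard the event of probability $o(1)$ that $\Phi$ is unsatisfiable. At most $4^ne^{-0.02n}$ pairs of assignments agree on more than a $0.6$ fraction of the variables. So by~\eqref{e:count}, two independent uniform solutions whp agree on at most this fraction. Hence $\E[q_v(1-q_v)]\ge0.2-o(1)$. By non-reconstruction, there is a constant $s^*$ such that
\[
\E\min\{q_{v,s^*},1-q_{v,s^*}\}\ge0.15\qquad\text{for all large $n$.}
\]

Let $\Pi_s$ be the empirical law of the $2n$ numbers $q_{u,s}$ and $1-q_{u,s}$, and let $\Pi=(\Pi_s)_{s\le s^*}$. Each $\Pi_s$ is an experiment, and $\Pi_0$ is perfect. With probability at least $1/8$, we have $\sR_{1/2}(\Pi_{s^*})\ge1/10$. Put
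\[
D_{s,t}(\Pi)=\sR_t(\Pi_{s+1})-\sR_t(\cT\Pi_s).
\]
It suffices to prove that $\E\max_{s,t}D_{s,t}\le k^{-4}$ for large $n$. Indeed, the maximum is nonnegative because $D_{s,0}=0$, so Markov's inequality then gives a realization of $\Pi$ with all the required properties.

The functions $D_{s,t}$ are Lipschitz in $t$, and uniformly continuous in $\Pi$ for the total variation distance. Take exponential weights on a fine finite grid of pairs $(s,t)$. This gives uniformly continuous weights $w_{s,t}(\Pi)\ge0$ with sum $1$, such that $\sum w_{s,t}D_{s,t}\ge\max D_{s,t}-k^{-5}$. We will show that $\E\sum w_{s,t}D_{s,t}\le2k^{-5}+o(1)$.

\paragraph{Removing a variable.}
Let $v$ be a uniform variable and $d$ its degree. Let $\Phi'$ be the formula on the other variables formed by the clauses that avoid $v$. Let $\mathbb U$ be the law of $(\Phi,\sigma,v)$. Define another law $\mathbb U'$ as follows. Keep $v$, $d$ and $\Phi'$, sample $\sigma$ from $\mu_{\Phi'}$, and give $v$ a uniform value. Then choose the $d$ clauses containing $v$ independently and uniformly among those satisfied by $\sigma$. The density of $\mathbb U'$ with respect to $\mathbb U$ is
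\[
Y=\frac{Z(\Phi)}{2(1-2^{-k})^dZ(\Phi')},\qquad\text{and}\qquad\E[Y\mid\Phi',d]=1.
\]
Let $q$ be the agreement fraction of two independent samples from $\mu_{\Phi'}$. A random clause containing $v$ is violated by extensions of both samples with probability at most $2^{-k}q^{k-1}$. Hence
\[
\E[Y^2\mid\Phi',d]\le\E\big[\exp(2^{1-k}q^{k-1}d)\mid\Phi',d\big].
\]
Since $Z(\Phi')\ge Z(\Phi)/2$, we again have $q\le0.6$ whp. Also $\P(d>2k\alpha_0)\le e^{-k}$. It follows that
\[
\E|Y-1|\le(5\lambda_0\,0.6^{k-1})^{1/2}+2e^{-k}+o(1).
\]
So $\mathbb U$ and $\mathbb U'$ are within total variation distance $k^{-5}$ for large $n$.

\paragraph{The recursion under $\mathbb U'$.}
Let $\cT^{(d)}$ denote $\cT$ conditioned on there being $d$ clauses. Then $\cT$ is the mixture of the $\cT^{(d)}$ over $d\sim\Poi(k\alpha_0)$. Let $\Pi'$ be the analogue of $\Pi$ for $\Phi'$. Whp $\Pi'$ is within $o(1)$ of $\Pi$, and the radius-$s^*$ balls in $\Phi'$ around the neighbors of $v$ are disjoint.

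In that case $q_{v,s+1}=A_1/(A_0+A_1)$. Here $A_b$ is the product of $1-\pi$ over the clauses that the value $b$ at $v$ does not satisfy, and $\pi$ is computed from the numbers $q_{u,s}$ in $\Phi'$.

Relative to the law in which the $d$ clauses are unconditioned, $\mathbb U'$ has density $(1-2^{-k})^{-d}$ times the indicator that $\sigma$ satisfies them. Under the unconditioned law, resample the value of $v$. Also resample, from $\mu_{\Phi'}$, the values at distance less than $s$ from its neighbors. This preserves the law and the neighbors' numbers $q_{u,s}$, and whp changes $\Pi'$ by $o(1)$. We may therefore replace the indicator by its conditional expectation $(A_0+A_1)/2$.

Given $\Phi'$ and $\sigma$, the literals of the unconditioned clauses are asymptotically independent and uniform. So their posteriors are independent samples from $\Pi'_s$. The law obtained by weighting these samples by $(A_0+A_1)/(2(1-2^{-k})^d)$ is exactly that of $\cT^{(d)}\Pi'_s$. We conclude that
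\[
\E_{\mathbb U'}\big[w_{s,t}(\Pi)\min\{q_{v,s+1},1-q_{v,s+1},t\}\big]=\E_{\mathbb U'}\big[w_{s,t}(\Pi)\,\sR_t(\cT^{(d)}\Pi_s)\big]+o(1).
\]

Sum over the grid, and replace $\mathbb U'$ by $\mathbb U$ on both sides, at a total cost of at most $2k^{-5}$. Now average over $v$. The left side becomes $\E\sum w_{s,t}\sR_t(\Pi_{s+1})$. The empirical degree distribution converges in probability to $\Poi(k\alpha_0)$, so the right side becomes $\E\sum w_{s,t}\sR_t(\cT\Pi_s)+o(1)$. This is the required bound.\qed

\appendix
\section{Missing proofs in Section~\ref{s:random}}\label{s:missing}

\begin{proof}[Proof of Lemma~\ref{l:peel}]
Suppose that some family violates the definition. Restrict $B$ to the variables that occur in the family. Each of them occurs at least twice, so
\[
Y:=\sum_{c:\,|c\cap B|\ge K}|c\cap B|\ge2|B|.
\]
Fix a nonempty set $B$ with $|B|=\xi n\le\delta_3n$, and put $e^\theta=\xi^{-2/3}$. A random clause has $j$ variables in $B$ with probability at most $(k\xi)^j$. Also $k\xi^{1/3}\le\xi^{1/4}$ and $2\alpha\le\xi^{-301}$. Hence
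\[
\E e^{\theta Y}\le\exp\Big(\alpha n\sum_{j\ge K}(k\xi^{1/3})^j\Big)\le e^{|B|}.
\]
The probability that some set of this size has $Y\ge2|B|$ is at most $(e^2\xi^{1/3})^{|B|}$. The sum of these bounds over $1\le|B|\le\delta_3n$ is $o(1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:sprinkle}]
We may assume that both families are nonempty. Put $a=\ln(p'/p)$, and let $D(q\|p)$ be the binary relative entropy. For $q,q'\in[0,1]$, the variational formula gives
\[
aq\le D(q\|p)+p(e^a-1),\qquad-aq'\le D(q'\|p')+p'(e^{-a}-1).
\]
The last terms cancel on adding, so $a(q-q')_+\le D(q\|p)+D(q'\|p')$.

Sample $\Phi\sim\P_p(\cdot\mid\cB)$ and $\Phi'\sim\P_{p'}(\cdot\mid\cA)$ one element at a time, using a common uniform random number at each step. Let $q_i$ and $q_i'$ be the conditional probabilities of including the $i$th element. By the chain rule for relative entropy,
\[
at\le a\,\E|\Phi\setminus\Phi'|=a\sum_i\E(q_i-q_i')_+\le-\ln\P_p(\cB)-\ln\P_{p'}(\cA).\qedhere
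\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:trees}]
By monotonicity, we may take the pinning probability to be $\kappa=10^{-3}$. Let $W_0=\emptyset$. Let $W_{t+1}$ consist of the unpinned variables whose critical clauses all have a false variable in $W_t$. Let $w_t$ be the probability that the root lies in $W_t$, and put $y_t=\lambda(1-(1-w_t)^{k-1})$. Then $w_{t+1}=(1-\kappa)e^{y_t-\lambda}$. Since $\lambda\le\ln k+L+0.98$,
\[
y_{t+1}\ge\lambda\big(1-\exp(-e^{y_t-0.985}/\lambda)\big).
\]
For large $k$, this has three consequences:
\begin{itemize}
\item if $y_t\le100$, then $y_{t+1}\ge e^{y_t-0.99}\ge y_t+0.01$;
\item if $y_t\ge100$, then $y_{t+1}\ge\min\{y_t^2,\lambda/2\}$;
\item if $y_t\ge\lambda/2$, then $y_{t+1}\ge\lambda-1$.
\end{itemize}

Define $h$ by $(1-\kappa)e^{h-\lambda}=16j_i/k$. Then $1\le h\le\lambda-1$, and $h\le3L$ for $i=1,2$. Let $t^*$ be the first time at which $y_t\ge h$. By the three bounds above, $t^*+1<r$ and $\prod_{t<t^*}(1+y_t)=O(h^3)$. Thin $W_{t^*}$ by independent coins so that $y_{t^*}=h$, and define $W_{t^*+1}$ from the thinned set. The root lies in $W_{t^*+1}$ with probability $16j_i/k$.

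Given that a variable lies in $W_{t+1}$, it has $\Poi(y_t)$ critical clauses. Choose the first member of $W_t$ in each. The subtrees of the chosen variables are independent, each distributed as the tree conditioned on its root lying in $W_t$. Continuing in this way gives a repair tree with no pinned variable. Its conditional expected size is at most
\[
\prod_{t\le t^*}(1+y_t)=O(h^4)\le\ell_i/2.
\]
Markov's inequality completes the proof.
\end{proof}

\end{document}
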